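\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}

\newcommand{\cf}{{\mathcal F}}
\newcommand{\cg}{{\mathcal G}}
\newcommand{\cn}{{\mathcal N}}
\newcommand{\E}{{\mathbb E}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Var}{{\rm Var}}
\newcommand{\Cov}{{\rm Cov}}
\newcommand{\ind}{{\bf 1}}

\begin{document}

\title[KMT approximation under strong mixing]{Can sums of strongly mixing
variables be approximated at the Koml\'os--Major--Tusn\'ady rate?}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Partial sums of independent, identically distributed, centered variables
with a moment of order $p>2$ can be coupled with Gaussian partial sums up to
an almost sure error $o(n^{1/p})$. For general strongly mixing sequences, the
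known rates do not go below $n^{1/4}$. We prove that the rate $o(n^{1/p})$
holds for stationary strongly mixing sequences, for every $p>2$ and in every
dimension, under the condition
$\int_0^1\alpha^{-1}(u)^{p-1}Q(u)^p\,du<\infty$. For independent variables
this is the moment condition of order $p$. A counter-example shows that the
required rate of mixing is sharp. The proof solves approximately a Poisson
equation for all polynomials up to a fixed degree. It then recycles a
smoothing noise from one block to the next, so that the coupling errors
telescope.
\end{abstract}

\maketitle

\section{Introduction}

Let $(X_i,i\in\Z)$ be a stationary sequence of centered random vectors and
set $S_n=X_1+\cdots+X_n$. A strong approximation of order $p$ is a
construction of independent, identically distributed (i.i.d.) centered
Gaussian vectors $(Z_i,i\geq1)$ such that
\begin{equation}\label{eq:kmt}
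S_n-\sum_{i=1}^nZ_i=o(n^{1/p})\quad\text{a.s.}
\end{equation}
When the $X_i$ are independent and $p>2$, this is possible as soon as
$\E[|X_0|^p]<\infty$. The result is due to Koml\'os, Major and Tusn\'ady
\cite{kmt} and Major \cite{major} on the real line; see Einmahl
\cite{einmahl} for random vectors.

The extension to strongly mixing sequences has been studied since the work of
Philipp and Stout \cite{ps}, Berkes and Philipp \cite{bp} and Kuelbs and
Philipp \cite{kp}. Rio \cite{rio95} obtained the error
$o(\sqrt{n\log\log n})$ under the case $p=2$ of condition \eqref{eq:cond}
below. The closest result to ours is that of Merlev\`ede and Rio \cite{mr12}:
for real variables and $2<p<3$, condition \eqref{eq:cond} gives the error
$O(n^{1/p}(\log n)^{1/2-1/p})$. Martingale methods reach $n^{1/4}$ up to
logarithmic factors \cite{ddm}, and Gou\"ezel \cite{gouezel} reaches
$n^{1/4+\varepsilon}$ in any dimension under a spectral assumption.

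Berkes, Liu and Wu \cite{blw} proved \eqref{eq:kmt} for every $p>2$ when
$X_i$ is a suitable function of an i.i.d.\ sequence. Their approach has been
extended to random vectors \cite{kw}, to random iterates \cite{cdm} and to
some dynamical systems \cite{cdkm}. Regeneration gives the rate $O(\log n)$
for bounded functions of a class of geometrically ergodic Markov chains
\cite{mr15}. These arguments all use an underlying independent structure,
which a mixing assumption does not provide. To our knowledge, whether strong
mixing alone allows any rate below $n^{1/4}$ has remained open, even for
bounded $1$-dependent sequences.

Our main result, Theorem \ref{theo:main}, gives the rate $o(n^{1/p})$ for
every $p>2$, with no logarithmic loss. Section \ref{sec:did} presents the
method and two statements for real variables:
\begin{itemize}
\item[-] Proposition \ref{prop:cases} lists explicit moment and mixing
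conditions under which \eqref{eq:kmt} holds;
\item[-] Proposition \ref{prop:sharp} shows that the mixing condition cannot
be relaxed for bounded variables.
\end{itemize}

We share the Poisson equation viewpoint of the control variate principle used by Delmas and
Jourdain \cite{dj} to analyze waste-recycling Monte Carlo. The best
correction of an empirical mean by conditional expectations is built from the
solution of the Poisson equation, and a truncated series provides an
approximate solution. (The associated martingale goes back to Gordin
\cite{gordin}.) We consider an analogous equation for all the polynomials of the sum up
to a fixed degree. This produces i.i.d.\ non-Gaussian increments whose sums
stay close to $S_n$, and to which the independent theory applies.

Several classical devices also enter. The equation we solve is a truncated
form of the eigenvalue equation of Nagaev \cite{nagaev}, and moments are
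compared through Lindeberg's Taylor expansion. Smoothing of blocks by
independent noise appears in \cite{gouezel}, and successive conditional
couplings in \cite{bp,mr12}. The step we believe to be new is the backward
coupling of Lemma \ref{lem:recycle}.

The theorem is stated in Section \ref{sec:main} and proved there, except for
the case of a vanishing asymptotic variance, which is treated in Section
\ref{sec:deg}. Section \ref{sec:ce} contains the counter-example.

\section{Didactic version of the results}\label{sec:did}

In this section the $X_i$ are real. We set $\cf_n=\sigma(X_i,i\leq n)$ and
$\cg_n=\sigma(X_i,i\geq n)$. With the normalization of \cite{rio17}, the
strong mixing coefficients are $\alpha_0=1/2$ and
\begin{equation}\label{eq:alpha}
\alpha_n=2\sup\big\{|\P(A\cap B)-\P(A)\P(B)|;\ A\in\cf_0,\ B\in\cg_n\big\},
\quad n\geq1.
\end{equation}

\subsection{The rate of approximation}

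Theorem \ref{theo:main} has the following consequence.

\begin{prop}\label{prop:cases}
Let $p>2$. On a sufficiently rich probability space, \eqref{eq:kmt} holds in
each of the following cases.
\begin{itemize}
\item[i)] $\alpha_n=0$ for $n$ large and $\E[|X_0|^p]<\infty$.
\item[ii)] $X_0$ is bounded and $\sum_n n^{p-2}\alpha_n<\infty$.
\item[iii)] For some $r>p$, $\E[|X_0|^r]<\infty$ and
$\sum_n n^{\frac{(p-1)r}{r-p}-1}\alpha_n<\infty$.
\item[iv)] $\alpha_n$ decreases geometrically and
$\E[|X_0|^p(\log^+|X_0|)^{p-1}]<\infty$.
\end{itemize}
\end{prop}

Case i) is exactly the condition of the independent case. The series in ii)
is also the right one. Lower bounds of this kind were given in \cite{mr12};
we prove the following version in Section \ref{sec:ce}.

\begin{prop}\label{prop:sharp}
Let $p>2$ and let $(L(n),n\geq1)$ be positive and non-increasing, with
$\sum_nL(n)/n=\infty$. There is a bounded centered stationary sequence with
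$\alpha_n=O(n^{1-p}L(n))$ such that, for any i.i.d.\ centered Gaussian
sequence $(Z_i,i\geq1)$ on the same space,
\[
\limsup_{n\to\infty}\ n^{-1/p}\Big|S_n-\sum_{i=1}^nZ_i\Big|=\infty
\quad\text{a.s.}
\]
\end{prop}

The next two paragraphs only outline the method. The proofs are in Section
\ref{sec:main}.

\subsection{A Poisson equation for polynomials}

Suppose that $X_i=f(\zeta_i)$ for a Markov chain $\zeta$ with kernel $P$. The
truncated series $F=\sum_{j=1}^{k-1}P^jf$ satisfies $F-PF=Pf-P^kf$. Its
defect in the Poisson equation for $Pf$ is thus
\[
P^kf(\zeta_0)=\E[S_k\,|\,\zeta_0]-\E[S_{k-1}\,|\,\zeta_0].
\]
When this defect is small, adding one term to a long sum does not change its
conditional mean given the past.

We ask for the same property for all the moments of order less than $k$. Cut
the sequence into blocks of length $m$ and let $T_b$ be the sum over the
first $b$ blocks, suitably truncated. We look for a variable $Y$, independent
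of the sequence, such that
\begin{equation}\label{eq:poisson}
\E[g(T_k)\,|\,\cf_0]\approx\E[g(T_{k-1}+Y)\,|\,\cf_0]
\quad\text{for all polynomials $g$ of degree less than $k$.}
\end{equation}
Taking expectations shows that the cumulants of $Y$ should be the differences
between those of $T_k$ and $T_{k-1}$. This choice works, with an error of
order $\alpha_m$. Indeed, a monomial of degree less than $k$ cannot involve
all the $k$ blocks, and a missing block separates the past from the future.

\subsection{Recycling the noise}

Let $\xi$ be an independent smooth noise whose size $R$ is larger than that
of a block. By Taylor's formula, \eqref{eq:poisson} implies that
$T_{b+1}+\xi$ and $T_b+\xi+Y$ are close in total variation, jointly with the
past up to block $b-k+1$.

The same noise appears on both sides. We can therefore start from
$V_N=T_N+\xi$ and go backward in time, writing at each step
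$V_{b+1}=V_b+Y_{b+1}$, where $V_b$ is a copy of $T_b+\xi$. The $Y_b$ turn out
to be i.i.d., and the distance between $V_b$ and $T_b$ remains of order $R$
however many steps are made. With a separate coupling for each block, the
errors would add up. Here only the probabilities of failure do.

The block length is subject to two constraints. The blocks must be long
enough for the cumulants of $Y$ to be nearly Gaussian, which ensures that $Y$
exists. They must be short enough for the Taylor remainders to be summable.
The choice \eqref{eq:m} below meets both.

\section{Main result for general strongly mixing sequences}\label{sec:main}

From now on $(X_i,i\in\Z)$ is stationary and centered, with values in $\R^d$,
and $\alpha_n$ is defined by \eqref{eq:alpha}. We write $|\cdot|$ for the
Euclidean and operator norms, and $\Cov(V)$ for the covariance matrix of a
vector $V$. For $u\in(0,1)$, set
\[
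\alpha^{-1}(u)=\sum_{n\geq0}\ind_{\{u<\alpha_n\}},\qquad
Q_V(u)=\inf\{t\geq0;\ \P(|V|>t)\leq u\},\qquad Q=Q_{X_0}.
\]
We assume that the probability space carries a uniform variable on $[0,1]$
independent of the sequence. It can be split into countably many independent
uniform variables.

\begin{theo}\label{theo:main}
Let $p>2$ and assume that
\begin{equation}\label{eq:cond}
\int_0^1\alpha^{-1}(u)^{p-1}Q(u)^p\,du<\infty.
\end{equation}
Then the series $\Sigma=\sum_{j\in\Z}\E[X_0X_j^{\top}]$ converges absolutely,
and there are independent vectors $(Z_i,i\geq1)$ with law $\cn(0,\Sigma)$
such that
\[
\Big|S_n-\sum_{i=1}^nZ_i\Big|=o(n^{1/p})\quad\text{a.s.}
\]
\end{theo}

Proposition \ref{prop:cases} follows, in any dimension. Indeed
$\int_0^1Q^r=\E[|X_0|^r]$, and for $\gamma>0$ the integral
$\int_0^1(\alpha^{-1})^\gamma$ is finite if and only if
$\sum_nn^{\gamma-1}\alpha_n$ is. This gives i), ii) and, by H\"older's
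inequality, iii). In case iv) we have $\alpha^{-1}(u)\leq C\log(2/u)$, and we
split the integral according to whether $Q(u)\leq u^{-1/(2p)}$ or not.

\subsection{Preliminary results}

We use four published results.

\begin{itemize}
\item[(R1)] (\cite{rio17}, Theorem 1.1.) If $V$ and $W$ are real, square
integrable and measurable with respect to $\cf_0$ and $\cg_n$ respectively,
with $n\geq1$, then $|\Cov(V,W)|\leq2\int_0^{\alpha_n}Q_VQ_W$. In particular
$|\Cov(V,W)|\leq2\alpha_n\|V\|_\infty\|W\|_\infty$.

\item[(R2)] (\cite{rio17}, Theorem 6.2.) Let $d=1$ and
$s_n^2=\sum_{1\leq i,j\leq n}|\Cov(X_i,X_j)|$. For $\lambda>0$ and $r\geq1$,
\[
\P\Big(\max_{i\leq n}|S_i|\geq4\lambda\Big)\leq
4\Big(1+\frac{\lambda^2}{rs_n^2}\Big)^{-r/2}
+\frac{4n}{\lambda}\int_0^1Q(u)\,\ind_{\{\alpha^{-1}(u)Q(u)>\lambda/r\}}\,du.
\]

\item[(R3)] (\cite{dmr} and the Cram\'er--Wold device.) If
$\sum_n\int_0^{\alpha_n}Q^2<\infty$, then $S_n/\sqrt n$ converges in
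distribution to $\cn(0,\Sigma)$.

\item[(R4)] (\cite{sakh} for $d=1$ and \cite{gz} in general; see also
\cite{zaitsev}.) Let $\gamma\geq2$ and let $\zeta_1,\ldots,\zeta_N$ be
i.i.d.\ centered vectors of $\R^d$ with identity covariance. They can be
coupled with i.i.d.\ standard Gaussian vectors $\eta_1,\ldots,\eta_N$ so that
\[
\E\Big[\max_{b\leq N}\Big|\sum_{j\leq b}(\zeta_j-\eta_j)\Big|^\gamma\Big]
\leq C(\gamma,d)\,N\,\E[|\zeta_1|^\gamma].
\]
\end{itemize}

We also use the following standard consequence of the existence of
conditional laws, which we call \emph{transfer}. If $(A',B')$ takes values in
a Polish space and $A$ has the law of $A'$, then there is a measurable
function $B$ of $A$ and of an independent uniform variable such that $(A,B)$
has the law of $(A',B')$.

We assume \eqref{eq:cond} and discard the trivial case $X_0=0$ a.s. The
letters $C$ and $R_0$ denote constants which depend only on $p$, $d$ and the
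law of the sequence, and which may increase from one line to the next.

Condition \eqref{eq:cond} is equivalent to
$\sum_n(n+1)^{p-2}\int_0^{\alpha_n}Q^p<\infty$. Since $Q$ is non-increasing,
$\int_0^aQ^p\geq a\,\E[|X_0|^p]$ for $a\in[0,1]$. As
$Q^2\leq1+Q^p$, we also get $\int_0^aQ^2\leq C\int_0^aQ^p$. Set
$\Gamma_j=\E[X_0X_j^\top]$. By (R1) and the monotonicity of $\alpha_n$, we
deduce that
\begin{equation}\label{eq:decay}
\alpha_n\leq Cn^{1-p}\quad(n\geq1)
\qquad\text{and}\qquad
\sum_{j\in\Z}(1+|j|)^{p-2}|\Gamma_j|<\infty.
\end{equation}
In particular $\Sigma$ is well defined. Moreover (R3) applies.

Fix the integer $k=\lfloor2p\rfloor+1$ and set
\[
\delta=\frac{p-2}{k-5/2}\in(0,1/2).
\]
Let $S_n^*=\max_{i\leq n}|S_i|$. Apply (R2) to each coordinate, with $r=2k$
and $\lambda=x/(4\sqrt d)$. Since $s_n^2\leq Cn$, we obtain
\begin{equation}\label{eq:tail}
\P(S_n^*>x)\leq C\Big(\frac n{x^2}\Big)^k+\frac nx\,h(x),\qquad x>0,\ n\geq1,
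\end{equation}
where
\[
h(x)=16\,d^{3/2}\int_0^1Q(u)\,
\ind_{\{\alpha^{-1}(u)Q(u)>x/(8k\sqrt d)\}}\,du.
\]
The function $h$ is non-increasing, and $\int_0^\infty x^{p-2}h(x)\,dx<\infty$
by Fubini's theorem and \eqref{eq:cond}. Define
\[
\Psi(R)=R^{-k}\int_0^Rx^{k-2}h(x)\,dx+R^{-2}\int_R^\infty h(x)\,dx
+R^{-p-\delta/2}.
\]
As $2<p<k$, we have $\Psi(R)\leq CR^{-p}$ for $R\geq1$. If
$R_j=\varepsilon2^{j/p}$, then $\sum_{R_j\geq x}R_j^{p-k}\leq Cx^{p-k}$ and
$\sum_{R_j\leq x}R_j^{p-2}\leq Cx^{p-2}$. Hence, by Fubini's theorem again,
\begin{equation}\label{eq:sum}
\sum_{j\geq0}2^j\,\Psi(\varepsilon2^{j/p})<\infty
\quad\text{for all }\varepsilon>0.
\end{equation}

\subsection{Reduction to a finite horizon}

\begin{prop}\label{prop:finite}
Assume \eqref{eq:cond}, and that either $\Sigma$ is positive definite, or
$d=1$ and $\Sigma=0$. Let $\Upsilon$ be a uniform variable independent of the
sequence. For $R\geq R_0$ and $n\geq R^2$, there is a family
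$(Z_1,\ldots,Z_n)$ of independent $\cn(0,\Sigma)$ vectors, which is
$\cf_n\vee\sigma(\Upsilon)$-measurable and independent of $\cf_0$, such that
\begin{equation}\label{eq:finite}
\P\Big(\max_{i\leq n}\Big|S_i-\sum_{j\leq i}Z_j\Big|>CR\Big)\leq C\,n\,\Psi(R).
\end{equation}
\end{prop}

\begin{proof}[Proof of Theorem \ref{theo:main}]
Decompose $X_i$ into its orthogonal projection on the range of $\Sigma$ and
its coordinates in an orthonormal basis of the kernel. Each of these
sequences satisfies \eqref{eq:cond}. It is therefore enough to consider the
two cases of Proposition \ref{prop:finite}.

By \eqref{eq:sum}, we can choose integers $j_1<j_2<\cdots$ such that
$2^{j_\ell/p}/\ell\geq R_0$ and
$\sum_{j\geq j_\ell}2^j\Psi(2^{j/p}/\ell)\leq2^{-\ell}$. Put
$R_j=2^{j/p}/\ell$ for $j_\ell\leq j<j_{\ell+1}$. Then
$R_j=o(2^{j/p})$, $R_j^2\leq2^j$ and $\sum_j2^j\Psi(R_j)<\infty$.

Let $(\Upsilon_j)$ be independent uniform variables, independent of the
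sequence. For $j\geq j_1$, apply Proposition \ref{prop:finite} to
$(X_{2^j+i},i\in\Z)$ with $n=2^j$, $R=R_j$ and $\Upsilon_j$. This defines the
family $(Z_i,\,2^j<i\leq2^{j+1})$. It is independent of $\cf_{2^j}$ and is a
function of the sequence and of $\Upsilon_j$. It is thus independent of
$\cf_{2^j}\vee\sigma(\Upsilon_{j'},j'<j)$, with respect to which the earlier
families are measurable. Complete with independent $\cn(0,\Sigma)$ vectors
for $i\leq2^{j_1}$. The whole sequence $(Z_i,i\geq1)$ is then i.i.d.

By the Borel--Cantelli lemma, a.s.\ the error on the $j$-th dyadic interval
is at most $CR_j$ for $j$ large. For $2^J<n\leq2^{J+1}$, the total error is
therefore at most $O(1)+C\sum_{j_1\leq j\leq J}R_j=o(2^{J/p})$.
\end{proof}

It remains to prove Proposition \ref{prop:finite}.

\subsection{Truncated blocks}

For $R\geq R_0$, we use the block length
\begin{equation}\label{eq:m}
m=\lfloor R^{2-2\delta}\rfloor,
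\end{equation}
so that $R\leq m\leq R^2$. For $b\geq1$, set
\[
B_b=S_{bm}-S_{(b-1)m},\qquad U_b=B_b\ind_{\{|B_b|\leq R\}},\qquad
D_b=B_b-U_b,
\]
and $T_b=U_1+\cdots+U_b$, with $T_0=0$.

\begin{lem}\label{lem:blocks}
For $R\geq R_0$, we have:
\begin{itemize}
\item[$(i)$] Each of the quantities
\[
R^{-k}m^{k/2},\quad\alpha_m,\quad\P(S_m^*>R),\quad R^{-2}\E[|D_1|^2],
\quad R^{-1}|\E[U_1]|,\quad R^{-k}\E[|U_1|^k]
\]
is at most $Cm\Psi(R)$.
\item[$(ii)$] $\E\big[|U_1/\sqrt m|^{k-1/2}\big]\leq C$.
\item[$(iii)$] $|\Cov(T_{j+1})-\Cov(T_j)-m\Sigma|\leq CmR^2\Psi(R)$ for
$1\leq j\leq k-1$.
\end{itemize}
\end{lem}

\begin{proof}
The definition of $\delta$ gives $\delta(k-2)=p-2+\delta/2$ and
$(p-2)(1-2\delta)=\delta(k-2p+3/2)\geq\delta/2$. Hence
\begin{equation}\label{eq:exponents}
R^{-k}m^{k/2}\leq mR^{-p-\delta/2}
\qquad\text{and}\qquad
m^{2-p}\leq CR^{2-p-\delta/2}.
\end{equation}
The first inequality is the first bound in $(i)$. The bound on $\alpha_m$
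follows from \eqref{eq:decay}, the second inequality and $m\geq R$.

We have $(m/R^2)^k\leq R^{-k}m^{k/2}$ and, since $h$ is non-increasing,
$h(R)/R\leq k\Psi(R)$. So \eqref{eq:tail} gives the bound on $\P(S_m^*>R)$.
Using \eqref{eq:tail} again, we get
\begin{align*}
\E[|D_1|^2]&=R^2\,\P(|S_m|>R)+2\int_R^\infty x\,\P(|S_m|>x)\,dx\\
&\leq CmR^2\Psi(R)+Cm^kR^{2-2k}+2m\int_R^\infty h(x)\,dx
\ \leq\ CmR^2\Psi(R).
\end{align*}
As $R|D_1|\leq|D_1|^2$ and $\E[U_1]=-\E[D_1]$, the bound on $\E[U_1]$
follows.

Let $r\in\{k-1/2,k\}$. Bounding the probability by $1$ for $x\leq\sqrt m$ and
by \eqref{eq:tail} otherwise, we obtain
\[
\E[|U_1|^r]\leq r\int_0^Rx^{r-1}\P(S_m^*>x)\,dx
\leq Cm^{r/2}+Cm\int_0^Rx^{r-2}h(x)\,dx.
\]
For $r=k$, this ends the proof of $(i)$. For $r=k-1/2$, the last integral is
at most $CR^{r-p}$. Since $\delta(r-2)=p-2$, we have
$R^{r-p}=R^{(1-\delta)(r-2)}\leq Cm^{(r-2)/2}$, which gives $(ii)$.

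For $(iii)$, start from $\Cov(S_n)=n\Sigma-\sum_i\min(|i|,n)\Gamma_i$. With
\eqref{eq:decay} and \eqref{eq:exponents}, this yields
\[
|\Cov(S_{(j+1)m})-\Cov(S_{jm})-m\Sigma|\leq m\sum_{|i|>m}|\Gamma_i|
\leq Cm\cdot m^{2-p}\leq CmR^2\Psi(R).
\]
Next, $T_j=S_{jm}-(D_1+\cdots+D_j)$, and
\[
\E[|D_b||B_{b'}|]\leq\E[|D_b|(R+|D_{b'}|)]\leq2\,\E[|D_1|^2].
\]
Expanding the covariance, we get
$|\Cov(T_j)-\Cov(S_{jm})|\leq C\,\E[|D_1|^2]$ for $j\leq k$. We conclude with
$(i)$.
\end{proof}

\subsection{The approximate Poisson equation}

In the rest of this section, $\Sigma$ is positive definite. For power series
in $\theta\in\R^d$, the sign $\equiv$ means that the coefficients of total
degree less than $k$ agree. Set $\varphi_j(\theta)=\E[e^{\theta\cdot T_j}]$.

\begin{lem}\label{lem:Y}
For $R\geq R_0$, there is a random vector $Y$ such that
$|Y|\leq C\sqrt m\leq R$ and
\begin{equation}\label{eq:Y}
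\E[e^{\theta\cdot Y}]\equiv\varphi_k(\theta)/\varphi_{k-1}(\theta).
\end{equation}
In particular $\E[Y]=\E[U_1]$ and $\Cov(Y)=\Cov(T_k)-\Cov(T_{k-1})$.
\end{lem}

\begin{proof}
Let $j\in\{k-1,k\}$ and let $R$ go to infinity. By Lemma \ref{lem:blocks}
$(i)$, $\P(T_j\neq S_{jm})\leq CR^{2-p}$ goes to $0$. By (R3), $T_j/\sqrt m$
thus converges in distribution to $\cn(0,j\Sigma)$. By Lemma \ref{lem:blocks}
$(ii)$, its moments of order less than $k$ converge as well. The coefficients
of degree less than $k$ of $(\varphi_k/\varphi_{k-1})(\theta/\sqrt m)$
therefore converge to those of $\exp(\theta^\top\Sigma\theta/2)$. In other
words, the moments prescribed for $Y/\sqrt m$ by \eqref{eq:Y} converge to
those of $\cn(0,\Sigma)$, and the moment of order $0$ equals $1$.

Let $K$ be the image by $\Sigma^{1/2}$ of the product of $d$ copies of the
set of nodes of the $k$-point Gauss--Hermite quadrature. There are positive
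weights on $K$ which reproduce the moments of $\cn(0,\Sigma)$ of order less
than $k$. No non-zero polynomial of degree less than $k$ vanishes on $K$. The
linear map sending real weights on $K$ to their moments of order less than
$k$ is therefore onto, hence open. For $R$ large, the prescribed moments are
thus those of a probability measure on $K$, which we take as the law of
$Y/\sqrt m$. The last assertion follows by taking logarithms in \eqref{eq:Y}.
\end{proof}

We take $Y$ independent of the sequence. The next lemma is the precise form
of \eqref{eq:poisson}. For a multi-index $a$, we write
$x^a=\prod_ix_i^{a_i}$ and $|a|=\sum_ia_i$.

\begin{lem}\label{lem:poisson}
Let $H$ be real and $\cf_0$-measurable, with $|H|\leq1$. For $|a|<k$,
\[
\Big|\E\big[H\,\big(T_k^a-(T_{k-1}+Y)^a\big)\big]\Big|\leq C\alpha_mR^{|a|}.
\]
\end{lem}

\begin{proof}
After dividing all the $U_b$ and $Y$ by $R$, we may assume that $|U_b|\leq1$,
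and we have to prove the bound $C\alpha_m$. Set
$\psi_j(\theta)=\E[He^{\theta\cdot T_j}]$. By \eqref{eq:Y},
\begin{equation}\label{eq:series}
\E\Big[H\big(e^{\theta\cdot T_k}-e^{\theta\cdot(T_{k-1}+Y)}\big)\Big]
\equiv\varphi_k\Big(\frac{\psi_k}{\varphi_k}
-\frac{\psi_{k-1}}{\varphi_{k-1}}\Big).
\end{equation}
The ratio $\psi_j/\varphi_j$ is the derivative at $t=0$ of
$\log\E[e^{tH+\theta\cdot T_j}]$. Writing $\kappa$ for joint cumulants and
using their multilinearity, we get
\begin{equation}\label{eq:cumulants}
\frac{\psi_k}{\varphi_k}-\frac{\psi_{k-1}}{\varphi_{k-1}}\equiv
\sum_{r=1}^{k-1}\frac1{r!}
\sum_{\substack{1\leq b_1,\ldots,b_r\leq k\\ \max_ib_i=k}}
\kappa(H,\theta\cdot U_{b_1},\ldots,\theta\cdot U_{b_r}).
\end{equation}

Consider one term. As $r\leq k-1$ and one of the $b_i$ equals $k$, some
$j\in\{1,\ldots,k-1\}$ differs from all the $b_i$. The variables then split
into two non-empty groups. The first consists of $H$ and the $U_{b_i}$ with
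$b_i<j$, and is $\cf_{(j-1)m}$-measurable. The second consists of the
$U_{b_i}$ with $b_i>j$, and is $\cg_{jm+1}$-measurable.

Each coefficient in $\theta$ of this term is a fixed polynomial in the mixed
moments of at most $k$ real variables bounded by $1$. By (R1), making the two
groups independent changes each mixed moment by at most $2\alpha_m$. It also
makes the cumulant vanish. The coefficients in \eqref{eq:cumulants} are thus
bounded by $C\alpha_m$. Those of $\varphi_k$ of degree less than $k$ are
bounded by $C$, and \eqref{eq:series} gives the result.
\end{proof}

\subsection{The recycling coupling}

Fix a $C^\infty$ probability density $\chi$ supported in the unit ball of
$\R^d$. Let $\xi$ have density $R^{-d}\chi(\cdot/R)$ and be independent of
$Y$ and of the sequence. For $b\geq k-1$, set
\[
A_b=(X_i,\ i\leq(b-k+1)m).
\]
Notice that $T_{b-k+1}$ is a function of $A_b$, and that $A_{k-1}$ generates
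$\cf_0$.

\begin{lem}\label{lem:step}
For $b\geq k-1$, the total variation distance between the laws of
$(A_b,T_{b+1}+\xi)$ and $(A_b,T_b+\xi+Y)$ is at most $Cm\Psi(R)$.
\end{lem}

\begin{proof}
Subtracting $T_{b-k+1}$ from the second component does not change the
distance. By stationarity, we may then assume that $b=k-1$. Write $A=A_{k-1}$.
For a measurable function $g$ with $|g|\leq1$, set
\[
\bar g(A,y)=\int g(A,z)\,R^{-d}\chi\big((z-y)/R\big)\,dz.
\]
Then $|\partial_y^a\bar g|\leq CR^{-|a|}$ for $|a|\leq k$. Taylor's formula at
$y=0$ gives
\begin{multline*}
\big|\E[\bar g(A,T_k)-\bar g(A,T_{k-1}+Y)]\big|
\leq\sum_{|a|<k}\frac1{a!}
\Big|\E\big[\partial_y^a\bar g(A,0)\big(T_k^a-(T_{k-1}+Y)^a\big)\big]\Big|\\
+CR^{-k}\,\E\big[|U_1|^k+|Y|^k\big].
\end{multline*}
The sum is at most $C\alpha_m$ by Lemma \ref{lem:poisson}. Since
$|Y|\leq C\sqrt m$, we conclude with Lemma \ref{lem:blocks} $(i)$.
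\end{proof}

\begin{lem}\label{lem:recycle}
Let $N\geq k$. From $(X_i,i\leq Nm)$ and independent uniform variables, one
can construct a family $(Y_1,\ldots,Y_N)$ of independent copies of $Y$, which
is independent of $\cf_0$ and satisfies
\[
\P\Big(\max_{b\leq N}\Big|T_b-\sum_{j\leq b}Y_j\Big|>4kR\Big)
\leq CNm\Psi(R).
\]
\end{lem}

\begin{proof}
We construct $V_N,V_{N-1},\ldots,V_{k-1}$, in this order, so that
\begin{equation}\label{eq:V}
(A_b,V_b)\ \text{ has the law of }\ (A_b,T_b+\xi).
\end{equation}
The original sequence is never modified. To start, let $V_N$ be the sum of
$T_N$ and an independent copy of $\xi$.

Let $k-1\leq b<N$ and assume that $V_{b+1}$ has been constructed. As $A_b$ is
a function of $A_{b+1}$, the pair $(A_b,V_{b+1})$ has the law of
$(A_b,T_{b+1}+\xi)$. The two laws in Lemma \ref{lem:step} have the same first
marginal, so we can couple their conditional laws given $A_b$ maximally. By
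transfer, this yields a function $V'$ of $(A_b,V_{b+1})$ and of a new uniform
variable, such that $(A_b,V')$ has the law of $(A_b,T_b+\xi+Y)$ and
$\P(V'\neq V_{b+1})\leq Cm\Psi(R)$. A second transfer yields a function
$(V_b,Y_{b+1})$ of $(A_b,V')$ and of another new uniform variable, such that
\[
(A_b,V',V_b,Y_{b+1})\ \text{ has the law of }\ (A_b,T_b+\xi+Y,T_b+\xi,Y).
\]
Thus \eqref{eq:V} holds at rank $b$, the vector $Y_{b+1}$ is a copy of $Y$
independent of $(A_b,V_b)$, and
\begin{equation}\label{eq:fail}
\P(V_{b+1}\neq V_b+Y_{b+1})\leq Cm\Psi(R).
\end{equation}

The subsequent steps use only $(A_b,V_b)$ and new uniform variables.
Therefore $Y_{b+1}$ is independent of $(A_{k-1},Y_k,\ldots,Y_b)$. It follows
that $A_{k-1},Y_k,\ldots,Y_N$ are mutually independent. We complete the
family with $k-1$ further independent copies $Y_1,\ldots,Y_{k-1}$ of $Y$.

We have $|T_b+\xi-T_{b-k+1}|\leq kR$, and $T_{b-k+1}$ is a function of $A_b$.
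So \eqref{eq:V} implies that a.s.\ $|V_b-T_{b-k+1}|\leq kR$. Consequently
\[
|V_{k-1}|\leq kR\qquad\text{and}\qquad|V_b-T_b|\leq2kR
\quad\text{for }k-1\leq b\leq N.
\]
By \eqref{eq:fail}, outside an event of probability at most $CNm\Psi(R)$, we
have $V_b=V_{k-1}+Y_k+\cdots+Y_b$ for all $k\leq b\leq N$. For such $b$,
\[
\Big|T_b-\sum_{j\leq b}Y_j\Big|\leq|T_b-V_b|+|V_{k-1}|+\sum_{j<k}|Y_j|
\leq4kR.
\]
For $b<k$, the left-hand side is always at most $2kR$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:finite} when $\Sigma$ is positive
definite}\label{sec:end}

We may assume that $n\Psi(R)\leq1$, since otherwise \eqref{eq:finite} is
trivial. Let $N=\lfloor n/m\rfloor$. As $n\geq R^2$, we have $N\geq k$ for
$R\geq R_0$. We call an event \emph{negligible} if its probability is at most
$Cn\Psi(R)$. All the auxiliary uniform variables below are extracted from
$\Upsilon$.

By Lemma \ref{lem:blocks} $(i)$, outside a negligible event,
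\begin{equation}\label{eq:osc}
\max_{0\leq b\leq N}\ \max_{i\leq m}|S_{bm+i}-S_{bm}|\leq R,
\quad\text{and hence}\quad S_{bm}=T_b\ \text{ for }b\leq N.
\end{equation}
The same lemma gives
\begin{equation}\label{eq:drift}
N|\E[U_1]|\leq CRn\Psi(R)\leq CR.
\end{equation}
Let $Y_1,\ldots,Y_N$ be given by Lemma \ref{lem:recycle}, and recall that
$\E[Y]=\E[U_1]$. Outside a negligible event, we thus have
\begin{equation}\label{eq:c1}
\max_{b\leq N}\Big|S_{bm}-\sum_{j\leq b}(Y_j-\E[Y])\Big|\leq CR.
\end{equation}

Set $\Lambda=\Cov(Y)^{1/2}$. By Lemmas \ref{lem:blocks} $(iii)$ and
\ref{lem:Y}, $|\Cov(Y)/m-\Sigma|\leq CR^2\Psi(R)\leq CR^{2-p}$. The matrix
square root is Lipschitz in a neighborhood of $\Sigma$. So, for $R\geq R_0$,
\[
|\Lambda-\sqrt m\,\Sigma^{1/2}|\leq C\sqrt m\,R^2\Psi(R),\qquad
|\Lambda|\leq C\sqrt m,\qquad|\Lambda^{-1}|\leq C/\sqrt m.
\]
The vectors $\zeta_j=\Lambda^{-1}(Y_j-\E[Y])$ are centered and bounded by
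$C$, with identity covariance. By (R4) with $\gamma=k$ and transfer, there
are i.i.d.\ standard Gaussian vectors $\eta_1,\ldots,\eta_N$, functions of
$(Y_1,\ldots,Y_N)$ and of a new uniform variable, such that
\begin{equation}\label{eq:c2}
\P\Big(\max_{b\leq N}\Big|\Lambda\sum_{j\leq b}(\zeta_j-\eta_j)\Big|>R\Big)
\leq CNR^{-k}m^{k/2}\leq Cn\Psi(R).
\end{equation}
Moreover, by Doob's inequality and since $R^2\Psi(R)\leq C$,
\begin{equation}\label{eq:c3}
\P\Big(\max_{b\leq N}\Big|(\Lambda-\sqrt m\,\Sigma^{1/2})
\sum_{j\leq b}\eta_j\Big|>R\Big)\leq CNmR^2\Psi(R)^2\leq Cn\Psi(R).
\end{equation}

A last transfer, from $(\eta_1,\ldots,\eta_N)$, gives independent
$\cn(0,\Sigma)$ vectors $Z_1,\ldots,Z_n$ whose sum over the $j$-th block is
$\sqrt m\,\Sigma^{1/2}\eta_j$ for each $j\leq N$. This family is
$\cf_n\vee\sigma(\Upsilon)$-measurable. It is a function of
$(Y_1,\ldots,Y_N)$ and of new uniform variables, so it is independent of
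$\cf_0$. By Doob's inequality in $L^k$, its partial sums move by more than
$R$ within a given block with probability at most
$CR^{-k}m^{k/2}\leq Cm\Psi(R)$. The event that this happens in some block,
including the last incomplete one, is negligible. Together with
\eqref{eq:osc}, \eqref{eq:c1}, \eqref{eq:c2} and \eqref{eq:c3}, this proves
\eqref{eq:finite}. \qed

\section{The degenerate case}\label{sec:deg}

We prove Proposition \ref{prop:finite} when $d=1$ and $\Sigma=0$, with
$Z_i=0$. Here the usual Poisson equation is enough, and its series can be
truncated after one term.

Assume again that $n\Psi(R)\leq1$ and set $N=\lfloor n/m\rfloor$. Lemma
\ref{lem:blocks}, \eqref{eq:osc} and \eqref{eq:drift} do not use the
positivity of $\Sigma$. Put $\bar U_b=U_b-\E[U_1]$ and
\[
F_b=\E[\bar U_{b+1}\,|\,\cf_{bm}],\qquad
\rho_b=\E[\bar U_{b+1}\,|\,\cf_{(b-1)m}],\qquad
\Delta_b=\bar U_b+F_b-F_{b-1}-\rho_b.
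\]
The $\Delta_b$ are stationary martingale increments for the filtration
$(\cf_{bm})$, and
\begin{equation}\label{eq:mart}
T_b=b\,\E[U_1]+F_0-F_b+\sum_{j\leq b}\Delta_j+\sum_{j\leq b}\rho_j.
\end{equation}
We have $|F_b|\leq2R$. By (R1),
$\E[|\rho_1|]=\Cov({\rm sign}(\rho_1),\bar U_2)\leq4R\alpha_m$.

Since $F_0+\rho_1=\E[\bar U_1+F_1\,|\,\cf_0]$ and $\E[F_0^2]=\E[F_1^2]$, we get
\begin{align*}
\E[\Delta_1^2]&=\E[(\bar U_1+F_1)^2]-\E[(F_0+\rho_1)^2]\\
&\leq\Var(U_1)+2\,\Cov(U_1,U_2)+2\,\E[|F_0\rho_1|]\\
&\leq\Var(T_2)-\Var(T_1)+16R^2\alpha_m\ \leq\ CmR^2\Psi(R),
\end{align*}
where the last inequality comes from Lemma \ref{lem:blocks} $(i)$ and
$(iii)$ with $\Sigma=0$. The inequalities of Doob and Markov now give
\[
\P\Big(\max_{b\leq N}\Big|\sum_{j\leq b}\Delta_j\Big|>R\Big)
+\P\Big(\sum_{j\leq N}|\rho_j|>R\Big)\leq CNm\Psi(R)\leq Cn\Psi(R).
\]
With \eqref{eq:mart}, \eqref{eq:drift} and \eqref{eq:osc}, this proves
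\eqref{eq:finite}. The proof of Theorem \ref{theo:main} is complete. \qed

\section{A counter-example}\label{sec:ce}

We prove Proposition \ref{prop:sharp}. Set $\nu(\ell)=\ell^{-p-1}L(\ell)$ for
$\ell\geq1$. Consider a Poisson point process on $\Z\times\{1,2,\ldots\}$ with
intensity $\nu(\ell)$ at $(i,\ell)$. A point $(i,\ell)$ covers the interval
$\{i,\ldots,i+\ell-1\}$. A given site is uncovered with probability
$q=\exp(-\sum_\ell\ell\nu(\ell))\in(0,1)$. The sequence
\[
X_i=\ind_{\{i\text{ is uncovered}\}}-q
\]
is stationary, centered and bounded.

For $n\geq1$, the mean number of intervals containing both $0$ and $n$ is
\[
\beta_n=\sum_{\ell>n}(\ell-n)\nu(\ell)\leq Cn^{1-p}L(n).
\]
If these intervals are removed, then $(X_i,i\leq0)$ and $(X_i,i\geq n)$
depend on disjoint parts of the point process, and are independent. The
removal changes the sequence with probability at most $\beta_n$. Hence
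$\alpha_n\leq6\beta_n=O(n^{1-p}L(n))$.

Fix an integer $a\geq1$ and set $\ell_i=\lceil ai^{1/p}\rceil$ for $i\geq1$.
Let $E_i$ be the event that there is a point $(i+1,\ell)$ with
$\ell\geq\ell_i$. These events are independent, and
\[
\sum_{i\geq1}\sum_{\ell\geq\ell_i}\nu(\ell)
=\sum_{\ell\geq1}\nu(\ell)\lfloor(\ell/a)^p\rfloor=\infty,
\]
because $\sum_\ell L(\ell)/\ell=\infty$. So a.s.\ infinitely many $E_i$
occur. On $E_i$, we have $S_{i+\ell_i}-S_i=-q\ell_i$.

On the other hand, for any i.i.d.\ centered Gaussian sequence, the
Borel--Cantelli lemma shows that a.s.
\[
Z_{i+1}+\cdots+Z_{i+\ell_i}=O\big(\sqrt{\ell_i\log i}\big)=o(\ell_i).
\]
As $i+\ell_i\sim i$, the upper limit in Proposition \ref{prop:sharp} is a.s.\
at least $qa/2$. Since $a$ is arbitrary, it is infinite. \qed

\section{Other remarks}

\subsection{Markov chain Monte Carlo}

For a stationary Markov chain with kernel $P$ and invariant law $\pi$, the
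coefficient $\alpha_n$ is bounded by a constant times
$\int\pi(dx)\|P^n(x,\cdot)-\pi\|_{TV}$. Theorem \ref{theo:main} thus applies
to vector-valued functions of the chain given only a rate of convergence in
total variation, with no regeneration construction. It also applies to the
waste-recycling and control variate estimators of \cite{dj}. Their summands
are functions of two consecutive states and of the proposals made in between,
which shifts the mixing coefficients by at most one index.

\subsection{What is not covered}

For bounded sequences with geometric mixing, Theorem \ref{theo:main} gives
the rate $o(n^\varepsilon)$ for each $\varepsilon>0$. We do not obtain the
rate $O(\log n)$ of \cite{kmt,mr15}. Also, the results of
\cite{mr12,ddm,gouezel,blw} allow some sequences which are not strongly
mixing, and for those sequences they are not consequences of ours.

\end{document}
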